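\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),leftmargin=*}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{con}[thm]{Construction}
\newtheorem{eg}[thm]{Example}
\newcommand{\st}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\sN}{\mathsf N}
\newcommand{\sE}{\mathsf E}
\newcommand{\Tam}{\mathrm{Tam}}
\newcommand{\Dyck}{\mathrm{Dyck}}
\newcommand{\Camb}{\mathrm{Camb}}
\newcommand{\Fun}{\mathrm{Fun}}

\title{Stable equivalences of Tamari lattices and Dyck lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

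\begin{document}

\begin{abstract}
We prove Chapoton's conjecture that the Tamari lattice is derived equivalent
to the lattice of Dyck paths, and we deduce that the latter is fractionally
Calabi--Yau. The equivalence exists with coefficients in any stable
$\infty$-category, and it extends to all alt $\nu$-Tamari lattices. We also show
that every Cambrian lattice of classical type is equivalent in this sense to
the lattice of ideals of the root poset. The proofs exploit the infinite chains
of adjoint functors that come with stability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two classical partial orders live on the objects counted by the $n$-th Catalan
number. The \emph{Tamari lattice} $\Tam_n$ orders binary trees by rotation, and
the \emph{Dyck lattice} $\Dyck_n$ orders Dyck paths by inclusion. The second is
distributive, while the first is not even graded for $n\geq3$. Both have
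analogues for every finite root system $\Phi$. These are Reading's Cambrian
lattices $\Camb(\Phi,c)$, which depend on a Coxeter element $c$, and the lattice
$J(\Phi^+)$ of ideals of the poset of positive roots.

Chapoton conjectured that the incidence algebras of $\Tam_n$ and $\Dyck_n$ are
nevertheless derived equivalent, and he expects the same of $\Camb(\Phi,c)$ and
$J(\Phi^+)$; see \cite{cha:modules,cha:cy,clr}. Derived categories are examples
of stable homotopy theories, which suggests a stronger form of the problem.

\medskip
\textbf{Question:} Do the Tamari lattice and the Dyck lattice have the same
representations in every stable homotopy theory? If so, which feature of
stability is responsible, and does it account for other root systems as well?
\medskip

To be precise, call finite posets $P$ and $Q$ \emph{stably equivalent} if the
free stable $\infty$-categories on $P$ and on $Q$ are equivalent. Then
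$\Fun(P,\cC)\simeq\Fun(Q,\cC)$ for every stable $\infty$-category $\cC$,
naturally in exact functors. Taking for $\cC$ the bounded derived category of a
field gives a derived equivalence of incidence algebras. The notion is modeled
on the universal derived equivalences of Ladkani \cite{lad:universal} and the
strong stable equivalences of Groth and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{gs}.

Earlier results on these derived categories concern one side at a time. Ladkani
showed that the Cambrian lattices of a fixed simply laced type are derived
equivalent to each other \cite{lad:cluster}. Rognerud proved that Tamari
lattices are fractionally Calabi--Yau \cite{rog}. On the distributive side,
Y\i ld\i r\i m \cite{yil} and Gottesman \cite{got} established periodicity
results for the lattice of ideals of a rectangle. A combinatorial bridge is
provided by the alt $\nu$-Tamari lattices of Ceballos and Chenevi\`ere
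\cite{cc}. They interpolate between the $\nu$-Tamari lattice of \cite{pv} and
the lattice of paths above $\nu$, and they all have the same number of linear
intervals. We know of no earlier proof of the conjecture, although this account
may miss recent preprints. The following statement collects
Theorem~\ref{thm:tamari}, Corollary~\ref{cor:cy}, and
Theorem~\ref{thm:cambrian}.

\begin{thm*}\leavevmode
\begin{enumerate}
\item The lattices $\Tam_n$ and $\Dyck_n$ are stably equivalent for every $n$.
\item For every lattice path $\nu$, all alt $\nu$-Tamari lattices are stably
equivalent.
\item The lattice $\Dyck_n$ is fractionally Calabi--Yau over every field.
\item If $\Phi$ has type $\mathrm A_n$, $\mathrm B_n$, $\mathrm C_n$,
$\mathrm D_n$, or $\mathrm G_2$, then $\Camb(\Phi,c)$ and $J(\Phi^+)$ are stably
equivalent for every Coxeter element $c$.
\end{enumerate}
\end{thm*}

We do not treat the four remaining types $\mathrm F_4$, $\mathrm E_6$,
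$\mathrm E_7$, and $\mathrm E_8$.

The idea of the proof comes from Groth \cite{groth}, who characterizes stability
by the commutation of finite limits with finite colimits. He deduces in
\cite[\S4]{groth} that stability amounts to the following property: the
adjunctions attached to the two end points of $(0<1)$ extend to a doubly
infinite chain. The terms of this chain repeat up to equivalences. We apply
this mechanism to families of posets that are functorial in a totally ordered
set. All coface maps in a given degree then belong to one chain of adjoints, and
Serre functors carry each of them to the next.

\medskip
\textbf{Answer:} They do. Both lattices describe the ways of repeatedly adding
elements to a list and removing elements from its top. New elements enter at
the top for the Tamari lattice and at the bottom for the Dyck lattice. After
stabilization, each step of one procedure differs from the corresponding step
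of the other only by a Serre functor. Types $\mathrm B$ and $\mathrm C$ follow
from the same principle, and type $\mathrm D$ needs one further application of
it.
\medskip

Several other ingredients are borrowed. Serre functors and mutations go back to
Bondal and Kapranov \cite{bk}, and Lemma~\ref{lem:flip} is a version of
Ladkani's flip-flop \cite{lad:universal} that keeps track of adjoints.
Adjunctions between faces and degeneracies of stable $\infty$-categories are
central to \cite{dyc,djw}. The signs in Construction~\ref{con:P} were suggested
by the moon polyominoes studied in \cite{rub}.

In \S\ref{sec:serre} we assemble the formal tools, and in \S\ref{sec:towers} we
prove a general invariance theorem. It is applied to lattice paths in
\S\ref{sec:tamari}. The additional argument for type $\mathrm D$ occupies
\S\ref{sec:forks}, and \S\ref{sec:cambrian} deals with root systems.

\medskip
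\textbf{Prerequisites.} We use the elementary theory of stable
$\infty$-categories \cite[Ch.~1]{ha}. Posets are finite, subsets of products
carry the componentwise order, and $[m]=(0<\dots<m)$. An \emph{embedding} is an
isomorphism onto a full subposet, and an \emph{ideal} is a downward closed
subset. We write $\hom$ for mapping spectra and $(-)^\vee$ for
Spanier--Whitehead duality. To \emph{generate} means to generate under finite
limits and colimits.

\section{Serre functors, iterated adjoints, and cylinders}\label{sec:serre}

This section describes the chain of adjoints of an exact functor and its effect
on gluing constructions. The material is essentially known, but we need it in a
precise form.

For a poset $P$, let $\st P$ be the $\infty$-category of functors from
$P^{\mathrm{op}}$ to finite spectra. The representable object $h_x$ is the
constant sphere on $\{y\leq x\}$, extended by zero, and $\hom(h_x,Z)\simeq Z(x)$.
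By induction on the ideal generated by the support, the $h_x$ generate $\st P$.
Hence $\st P$ has finite mapping spectra, and it is the free stable
$\infty$-category on $P$.

A monotone map $f$ induces an exact functor $f_!$ with $f_!h_x=h_{f(x)}$, left
adjoint to the restriction $f^*$. It is fully faithful if $f$ is an embedding.
An adjunction $f\dashv g$ of monotone maps gives $f^*\simeq g_!$, and so
$f_!\dashv g_!$.

\begin{prop}\label{prop:serre}
There is an autoequivalence $S$ of $\st P$, the \emph{Serre functor}, with
natural equivalences $\hom(Z',SZ)\simeq\hom(Z,Z')^\vee$. The object $Sh_x$ is
the constant sphere on $\{y\geq x\}$, extended by zero.
\end{prop}

\begin{proof}
Put $(SZ)(y)=\hom(Z,h_y)^\vee$, which gives the stated value of $Sh_x$. Both
sides of the duality formula are exact in $Z'$ and agree on $P$, so they agree.
In particular, $\hom(Sh_x,Sh_y)\simeq(Sh_x)(y)^\vee$. This vanishes unless
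$x\leq y$, in which case it is a sphere generated by the image of $h_x\to h_y$.
Thus $S$ is fully faithful. The objects $Sh_x$ generate, by the dual induction
on supports, so $S$ is an equivalence.
\end{proof}

For an exact functor $F\colon\st P\to\st Q$ and $n\in\mathbb Z$ we write
\[
F^{[n]}=S^nFS^{-n}.
\]
This operation is compatible with composition and with adjunctions.

\begin{cor}\label{cor:chain}
Every exact functor $F\colon\st P\to\st Q$ belongs to a chain of adjoints
\[
\dots\dashv G^{[-1]}\dashv F\dashv G\dashv F^{[1]}\dashv G^{[1]}\dashv\cdots.
\]
In particular, equivalences commute with Serre functors, and an adjoint triple
$f\dashv g\dashv f'$ of monotone maps gives $f'_!\simeq(f_!)^{[1]}$.
\end{cor}

\begin{proof}
A right adjoint is given by $(GZ)(x)=\hom(Fh_x,Z)$. Moreover,
\[
\hom(GZ,SZ')\simeq\hom(Z',GZ)^\vee\simeq\hom(FZ',Z)^\vee\simeq\hom(Z,SFZ'),
\]
so $G\dashv F^{[1]}$. Conjugating by powers of $S$ gives the other adjunctions.
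\end{proof}

\begin{defn}
Let $G\colon\cA\to\cB$ be an exact functor of stable $\infty$-categories. A
\textbf{cylinder} on $G$ is a stable $\infty$-category $\cE$ with fully faithful
exact functors $u\colon\cA\to\cE$ and $v\colon\cB\to\cE$ such that
\begin{enumerate}
\item the images of $u$ and $v$ generate $\cE$, and $\hom(vb,ua)=0$ for all
$a,b$;
\item $v$ has a left adjoint $p$, the \textbf{projection}, and $pu\simeq G$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:unique}
Let $(\cE,u,v)$ and $(\cE',u',v')$ be cylinders on $G$ and $G'$, and let
$\alpha,\beta$ be equivalences with $\beta G\simeq G'\alpha$. Then there is an
equivalence $\Psi\colon\cE\to\cE'$ with $\Psi u\simeq u'\alpha$,
$\Psi v\simeq v'\beta$, and $p'\Psi\simeq\beta p$.
\end{lem}

\begin{proof}
The $\infty$-category of triples $(a,b,Ga\to b)$ depends only on $G$. By
adjunction it is the full subcategory of $\Fun([1],\cE)$ on the arrows
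$ua\to vb$. It is generated by the arrows $ua\to0$ and $0\to vb$, which the
fiber functor sends to $ua$ and $\Omega vb$.

The fiber functor is right adjoint to $e\mapsto(e\to0)$, so it preserves mapping
spectra out of $ua\to0$. It preserves mapping spectra out of $0\to vb$ because
$\hom(vb,ua')=0$. It is therefore an equivalence from the category of triples
to $\cE$. This gives $\Psi$ and the first two formulas. The third follows from
the second by passing to left adjoints.
\end{proof}

\begin{lem}\label{lem:flip}
Let $u\colon\st A\to\st P$ and $v\colon\st B\to\st P$ be fully faithful exact
functors whose images generate, and suppose that $\hom(ua,vb)=0$ for all $a,b$.
Let $\pi$ be the right adjoint of $v$. Then $(\st P,u^{[1]},\Sigma v)$ is a
cylinder on $\pi u$, with projection $\Omega\pi^{[-1]}$.
\end{lem}

\begin{proof}
We have $\hom(vb,u^{[1]}a)\simeq\hom(uS^{-1}a,vb)^\vee=0$, that is,
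$\pi u^{[1]}=0$. Let $u\dashv r\dashv u^{[1]}$ be as in
Corollary~\ref{cor:chain}. The hypotheses say that the images of $u$ and $v$
form a semiorthogonal decomposition, so the kernel of $r$ is the image of $v$.
Since $u$ is fully faithful, there is a canonical map $u\to u^{[1]}$ which is
inverted by $r$. Its fiber lies in the image of $v$, and applying $\pi$
identifies it. We obtain a fiber sequence
\[
v\pi u\longrightarrow u\longrightarrow u^{[1]}.
\]
Hence the images of $u^{[1]}$ and $v$ generate. The left adjoint $\pi^{[-1]}$ of
$v$ annihilates the image of $u$, so the sequence also gives
$\Omega\pi^{[-1]}u^{[1]}\simeq\pi u$.
\end{proof}

When $\pi u$ is an identity, this is the adjoint triple
$C\dashv1_!\dashv1^*$ of \cite[\S4]{groth}, which connects the cone of a
morphism with its target.

\begin{eg}\label{eg:cyl}
The \emph{cylinder} of a monotone map $g\colon A\to B$ is the poset $A\sqcup B$
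with the additional relations $a\leq b$ for $g(a)\leq b$. The inclusion of $B$
has a left adjoint extending $g$, so applying $\st-$ gives a cylinder on $g_!$.
The \emph{opposite cylinder} has instead the relations $b\leq a$ for
$b\leq g(a)$. It satisfies the hypotheses of Lemma~\ref{lem:flip} with
$\pi u=g_!$. By Lemma~\ref{lem:unique} the two posets are stably equivalent.
This is Ladkani's flip-flop.
\end{eg}

\section{Towers and cosimplicial posets}\label{sec:towers}

We now introduce two operations on families of posets. Each can be performed at
either end of a totally ordered set, and we show that the choice of end is
stably irrelevant.

\begin{defn}
A \textbf{tower} $Y$ is a sequence of embeddings of posets
$Y_0\subseteq Y_1\subseteq\cdots$. We write $Y\sim Y'$ if for every $m$ there
are equivalences $\st{Y_j}\simeq\st{Y'_j}$, $0\leq j\leq m$, which commute with
the transition functors up to natural equivalence. We define new towers by
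\[
(\mathrm{sh}\,Y)_m=Y_{m+1},\qquad
(\Gamma Y)_m=\{(r,y)\in[m]\times Y_m: y\in Y_r\}.
\]
\end{defn}

Let $\cT$ be a finite sequence of exact functors $F_j\colon\cT_{j-1}\to\cT_j$.
An \emph{iterated cylinder} on $\cT$ consists of functors
$u_j\colon\cE_{j-1}\to\cE_j$ and adjunctions
$p_j\colon\cE_j\rightleftarrows\cT_j:\!v_j$ such that $p_0$ is an equivalence
and $(\cE_j,u_j,v_j)$ is a cylinder on $F_jp_{j-1}$ for $j\geq1$.

\begin{lem}\label{lem:gamma}
An equivalence of sequences $\cT\simeq\cT'$ lifts to an equivalence between any
iterated cylinders on them, compatible with all $u_j$, $v_j$, and $p_j$. For a
tower $Y$, the categories $\st{(\Gamma Y)_j}$ form an iterated cylinder on the
categories $\st{Y_j}$, with $v_jh_y=h_{(j,y)}$. In particular, $Y\sim Y'$
implies $\Gamma Y\sim\Gamma Y'$.
\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{lem:unique} by induction on $j$. For the
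second, $(\Gamma Y)_j$ is the cylinder of the map $(\Gamma Y)_{j-1}\to Y_j$,
$(r,y)\mapsto y$, and its projection is given by the same formula.
\end{proof}

\begin{defn}
A \textbf{cosimplicial poset} will mean a functor $X$ from finite nonempty
totally ordered sets to posets such that $f\leq g$ implies $X(f)\leq X(g)$,
both orders being pointwise.
\end{defn}

An inclusion $L'\subseteq L$ has a retraction, so we may regard $X(L')$ as a
full subposet of $X(L)$. In particular, $X$ has an underlying tower
$X[0]\subseteq X[1]\subseteq\cdots$, which we also denote by $X$. The cofaces
$\delta^i\colon[m-1]\to[m]$ and the codegeneracies satisfy
$\delta^{i+1}\dashv\sigma^i\dashv\delta^i$, and $X$ preserves adjunctions.
Corollary~\ref{cor:chain} therefore gives
\begin{equation}\label{eq:faces}
X(\delta^i)_!\simeq\bigl(X(\delta^m)_!\bigr)^{[m-i]},\qquad 0\leq i\leq m.
\end{equation}

\begin{con}
Let $\star$ denote concatenation of totally ordered sets. From a cosimplicial
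poset $X$ we obtain the cosimplicial posets $X([0]\star-)$ and $X(-\star[0])$,
as well as
\[
\Gamma^+X(L)=\{(x,y): y\in X(L_{\leq x})\},\qquad
\Gamma^-X(L)=\{(x,y): y\in X(L_{\geq x})\}.
\]
The last two are subfunctors of $L\mapsto L\times X(L)$. The underlying towers
of $X([0]\star-)$ and $\Gamma^+X$ are $\mathrm{sh}\,X$ and $\Gamma X$.
\end{con}

\begin{prop}\label{prop:ends}
For every cosimplicial poset $X$ we have
\[
X(-\star[0])\sim\mathrm{sh}\,X\qquad\text{and}\qquad\Gamma^-X\sim\Gamma X.
\]
\end{prop}

\begin{proof}
The first two towers have the same terms. Their transition maps
$X[m]\to X[m+1]$ are $X(\delta^m)$ and $X(\delta^{m+1})$, respectively. By
\eqref{eq:faces} we have $X(\delta^m)_!\,S\simeq S\,X(\delta^{m+1})_!$, so the
Serre functors form the required equivalence.

For the second claim put $\cE_m=\st{\Gamma^-X[m]}$ and $\cT_m=\st{X[m]}$. Let
$u_m$ and $F_m$ be the respective transition functors, induced by $\delta^m$. By
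\eqref{eq:faces}, the functors induced by $\delta^0$ are $u_m^{[m]}$ and
$F_m^{[m]}$. Let $\pi_m\colon\cE_m\to\cT_m$ be induced by $(x,y)\mapsto y$. This
map is natural in $L$, and so
\[
\pi_mu_m^{[m]}\simeq F_m^{[m]}\pi_{m-1}.
\]

The embedding $y\mapsto(0,y)$ of $X[m]$ into $\Gamma^-X[m]$ is left adjoint to
$(x,y)\mapsto y$. Its image is an ideal, whose complement is the image of
$\delta^0$. Lemma~\ref{lem:flip} thus exhibits $\cE_m$ as a cylinder on
$F_m^{[m]}\pi_{m-1}$, with first inclusion $u_m^{[m+1]}$ and projection
$\Omega\pi_m^{[-1]}$.

Apply $(-)^{[-m-1]}$ to all these functors, and suspend the second inclusion
$m-1$ more times. Then $\cE_m$ becomes a cylinder with first inclusion $u_m$ and
projection
\[
p_m=\Omega^m\pi_m^{[-m-2]},
\]
on the functor
$\Omega^{m-1}F_m^{[-1]}\pi_{m-1}^{[-m-1]}\simeq F_m^{[-1]}p_{m-1}$. Since $p_0$
is an equivalence, $(\cE_m,u_m)$ is an iterated cylinder on the sequence
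$(\cT_m,F_m^{[-1]})$. The Serre functors identify this sequence with
$(\cT_m,F_m)$, and Lemma~\ref{lem:gamma} finishes the proof.
\end{proof}

\begin{con}\label{con:P}
Let $I_1\subseteq\dots\subseteq I_k$ be nonempty intervals in a finite totally
ordered set, and let $\varepsilon\in\{+,-\}^k$. For $x\in I_i$ put
\[
R_i(x)=\begin{cases}\{z\in I_i: z>x\}&\text{if }\varepsilon_i=+,\\
\{z\in I_i: z<x\}&\text{if }\varepsilon_i=-.\end{cases}
\]
For a cosimplicial poset $X$, let $P(I,\varepsilon;X)$ be the poset of all
$(x_1,\dots,x_k,y)$ in $I_1\times\dots\times I_k\times X(I_k)$ such that
\[
x_j\notin R_i(x_i)\ \text{ for all } i<j,\qquad
y\in X\Bigl(I_k\setminus\bigcup_iR_i(x_i)\Bigr).
\]
For a tower $Y$ and integers $1\leq n_1\leq\dots\leq n_k$, let
$D(n_1,\dots,n_k;Y)$ be the poset of all $(d_1,\dots,d_k,y)$, with integers
$d_j$, such that
\[
0\leq d_1<n_1,\qquad 0\leq d_{j+1}\leq d_j+n_{j+1}-n_j,\qquad y\in Y_{d_k}.
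\]
\end{con}

\begin{thm}\label{thm:main}
If $X\sim Y$, then $P(I,\varepsilon;X)$ is stably equivalent to
$D(|I_1|,\dots,|I_k|;Y)$. In particular, its stable equivalence class depends
neither on the signs nor on the positions of the intervals.
\end{thm}

\begin{proof}
Write $n_j=|I_j|$ and $I_{j+1}=A_j\star I_j\star B_j$. Define cosimplicial posets
$X^j$ and towers $Y^j$ by descending induction:
\begin{align*}
X^k&=\Gamma^{\varepsilon_k}X,&
X^j&=\Gamma^{\varepsilon_j}\bigl(X^{j+1}(A_j\star-\star B_j)\bigr),\\
Y^k&=\Gamma Y,&
Y^j&=\Gamma\bigl(\mathrm{sh}^{\,n_{j+1}-n_j}Y^{j+1}\bigr).
\end{align*}
An element of $X^1(I_1)$ consists of some $x_1\in I_1$ and an element of
$X^2(I_2\setminus R_1(x_1))$. Continuing in this way shows that
$X^1(I_1)=P(I,\varepsilon;X)$. Similarly, $Y^1_{n_1-1}=D(n_1,\dots,n_k;Y)$. The
relation $\sim$ is preserved by $\mathrm{sh}$ and, by Lemma~\ref{lem:gamma}, by
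$\Gamma$. Hence Proposition~\ref{prop:ends} gives $X^j\sim Y^j$ for
$j=k,\dots,1$.
\end{proof}

\section{Tamari lattices and Dyck lattices}\label{sec:tamari}

For the first application we take $X$ to be the constant one-point poset $*$.

We recall the definitions of \cite{cc}. Let
$\nu=\sE^{\nu_0}\sN\sE^{\nu_1}\cdots\sN\sE^{\nu_k}$, $k\geq1$, be a path of north
and east steps. A \emph{$\nu$-path} has the same end points as $\nu$ and stays
weakly above it. Fix integers $0\leq\delta_i\leq\nu_i$ for $1\leq i\leq k$. Give
the $i$-th north step of a path the weight $\delta_i$, and every east step the
weight $-1$. The \emph{excursion} of a north step is the shortest subpath of
total weight zero that starts with it. If the north step is preceded by an east
step, then exchanging that east step with the excursion is a \emph{rotation}.

The \emph{alt $\nu$-Tamari lattice} $\Tam_\nu(\delta)$ is the set of $\nu$-paths
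with the order generated by rotations. For $\delta_i=\nu_i$ it is the
$\nu$-Tamari lattice, and for $\delta=0$ it is ordered by inclusion. When
$\nu=(\sN\sE)^n$, these two cases are $\Tam_n$ and $\Dyck_n$.

\begin{lem}\label{lem:paths}
Let $I_1$ have $\nu_0+1$ elements, and obtain $I_{i+1}$ from $I_i$ by adding
$\delta_i$ elements at the top and $\nu_i-\delta_i$ elements at the bottom. Then
$\Tam_\nu(\delta)\cong P\bigl((I_1,\dots,I_k),(+,\dots,+);*\bigr)$.
\end{lem}

\begin{proof}
Read a path while maintaining a list, which is initially $I_1$. At an east step,
delete the largest element. At the $i$-th north step, record the largest element
as $x_i$ and then add $I_{i+1}\setminus I_i$. The path stays weakly above $\nu$
exactly when the list is never empty. The possible values of $x_i$ are the
elements of $L_i=I_i\setminus\bigcup_{l<i}R_l(x_l)$. We thus have a bijection of
the underlying sets.

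Suppose the $i$-th north step is preceded by an east step. That step deletes the
successor $z$ of $x_i$ in $L_i$. The weight accumulated along the excursion is
positive until the excursion ends. So all elements deleted or recorded after its
first step were added at the top during the excursion, and none of the elements
so added survives it. The rotation therefore replaces $x_i$ by $z$ and changes
no other entry.

Conversely, let $x<x'$ componentwise, and let $i$ be the first index at which
they differ. Both $x_i$ and $x'_i$ lie in $L_i$, so the successor $z$ exists and
$z\leq x'_i$. The rotation at the $i$-th north step produces $x''$ with
$x<x''\leq x'$. By induction, $x'$ is reached from $x$ by rotations.
\end{proof}

\begin{thm}\label{thm:tamari}
For a fixed path $\nu$, all the lattices $\Tam_\nu(\delta)$ are stably
equivalent. In particular, $\Tam_n$ and $\Dyck_n$ are stably equivalent, and
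their incidence algebras over any field are derived equivalent.
\end{thm}

\begin{proof}
The cardinalities of the intervals in Lemma~\ref{lem:paths} do not depend on
$\delta$, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{cor}\label{cor:cy}
Over any field, the Serre functor of the bounded derived category of $\Dyck_n$
satisfies $S^{2n+2}\cong\Sigma^{n(n-1)}$.
\end{cor}

\begin{proof}
This relation holds for $\Tam_n$ by the main theorem of \cite{rog}, and it is
invariant under derived equivalence.
\end{proof}

\section{Forks and total fibers}\label{sec:forks}

In type $\mathrm C$, the two lattices of interest will be built on the same
tower $M$. In type $\mathrm D$, the fork of the Dynkin diagram leads to two
different towers $U$ and $N$. The purpose of this section is to prove that
$U\sim N$.

\begin{con}\label{con:MUN}
For a totally ordered set $L$, consider symbols $b_{ij}=b_{ji}$ with $i,j\in L$,
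ordered by comparing the smaller indices and the larger indices. Let $M(L)$ be
the poset of ideals of this poset. A monotone map $f$ sends $\Lambda\in M(L)$ to
the ideal generated by the $b_{f(i)f(j)}$ with $b_{ij}\in\Lambda$. This makes $M$
a cosimplicial poset.

Adjoin a new least element $0$ to $L$. Let $U(L)$ be the poset of triples
$(p,q,\Lambda)$, with $p,q\in\{0\}\star L$ and $\Lambda\in M(L)$, such that
\[
b_{ii}\in\Lambda\iff i\leq\min(p,q),\qquad\text{and}\qquad
b_{pq}\in\Lambda\ \text{ if } p,q\neq0.
\]
Monotone maps, extended by $0\mapsto0$, preserve both conditions. So $U$ is a
cosimplicial poset too. We put $U_m=U(\{1,\dots,m\})$ and
$U_0=\{(0,0,\emptyset)\}$.

Finally, let $K_t$ be the poset of ideals of $\{b_{ij}:1\leq i<j\leq t\}$, so
that $K_0=K_1=\{\emptyset\}$, and put
\[
N_m=\{(p,q,\lambda): p,q\in[m],\ \lambda\in K_{\min(p,q)}\}.
\]
\end{con}

Both $U_m$ and $N_m$ contain the ideal
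$V_m=\{(p,q)\in[m]^2:\min(p,q)=0\}$, with third entry $\emptyset$. Our induction
has to keep track of it.

\begin{defn}
A \textbf{framed poset} of height $m$ is a poset $Y$ with a monotone
\emph{level} function $\ell\colon Y\to[m]$ and an embedding $V_m\subseteq Y$ on
which $\ell(p,q)=\max(p,q)$. Write $Y_j=\{\ell\leq j\}$. A \textbf{framed
equivalence} is an equivalence $\st Y\simeq\st{Y'}$ which carries each $\st{Y_j}$
onto $\st{Y'_j}$, and each $h_w$ with $w\in V_m$ to an object equivalent to
$h_w$.
\end{defn}

The posets $U_m$ and $N_m$ are framed, with levels defined by the subposets
$U_j$ and $N_j$. For a framed poset $Y$ of height $m$ we define two more.
\begin{enumerate}
\item The poset $\Gamma Y=\{(r,y):\ell(y)\leq r\leq m\}$ has height $m$. Its
level is $r$, and its framing is $w\mapsto(\ell(w),w)$.
\item The poset $Y^\sharp$ has height $m+1$. It is the cylinder of the map
$V_{m+1}\to V_m\subseteq Y$ which lowers each nonzero coordinate by one. It is
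framed by $V_{m+1}$, and the levels on $Y$ are raised by one.
\end{enumerate}

\begin{lem}\label{lem:framed}
A framed equivalence between $Y$ and $Y'$ induces framed equivalences between
$\Gamma Y$ and $\Gamma Y'$ and between $Y^\sharp$ and $Y'^\sharp$.
\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{lem:gamma}. For the second, compare the
two diagrams $V_m\to\st{Y'}$ given by the framings. They agree on objects, and
each sends every covering relation to a generator of
$\pi_0\hom(h_w,h_{w'})=\mathbb Z$. They therefore agree on these arrows up to
sign. Since $V_m$ is the free category on a tree, we can adjust the signs
starting from $(0,0)$ and obtain an equivalence of diagrams.

Lemma~\ref{lem:unique} now applies, with $\alpha$ the identity of
$\st{V_{m+1}}$. The resulting equivalence respects levels, because
$\st{(Y^\sharp)_j}$ is generated by $u\st{V_j}$ and $v\st{Y_{j-1}}$.
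\end{proof}

We need one more framed poset of height $k$, namely
\[
\widetilde N_k=\{(t,p,q,\lambda): t,p,q\in[k],\ t\leq\min(p,q),\ \lambda\in K_t\}.
\]
Its level is $\max(p,q)$, and its framing is $(p,q)\mapsto(0,p,q,\emptyset)$.

\begin{lem}\label{lem:recursion}
There are isomorphisms of framed posets $U_{k+1}\cong(\Gamma U_k)^\sharp$ and
$N_{k+1}\cong(\widetilde N_k)^\sharp$.
\end{lem}

\begin{proof}
Both are the identity on $V_{k+1}$. For an ideal $\Lambda$, let $n(\Lambda)$ be
the number of symbols $b_{1j}$ in it. Let $\Lambda'$ be obtained by deleting
these symbols and lowering all remaining indices by one. For $p,q\geq1$, the two
isomorphisms send $(p,q,\Lambda)$ to
\[
\bigl(n(\Lambda)-1,(p-1,q-1,\Lambda')\bigr)\qquad\text{and}\qquad
\bigl(n(\Lambda),p-1,q-1,\Lambda'\bigr),
\]
respectively. An ideal amounts to its first row together with an ideal
$\Lambda'$ that fits under this row. In $U_{k+1}$, the condition
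$b_{pq}\in\Lambda$ also forces $\max(p,q)\leq n(\Lambda)$, and it is equivalent
to this inequality when $\min(p,q)=1$. Hence the formulas give level preserving
isomorphisms on the complements of $V_{k+1}$. In all four posets,
$(p_0,q_0)\in V_{k+1}$ lies below the element corresponding to $(p,q,\Lambda)$
exactly when $p_0\leq p$ and $q_0\leq q$, and it never lies above it.
\end{proof}

It remains to compare $\widetilde N_k$ with $\Gamma N_k$. Each consists of two
copies of one poset, glued along a diagonal.

\begin{lem}\label{lem:double}
Let $d\colon H'\to H$ be an embedding with a right adjoint $g$. Let
$\alpha^\pm\colon H\to P$ be jointly surjective embeddings with
$\alpha^+d=\alpha^-d$, and suppose that $\alpha^\mp(y)\leq\alpha^\pm(x)$ if and
only if $y\leq dg(x)$. Then restriction is an equivalence
\[
\st P\longrightarrow\st H\times_{\st{H'}}\st H,
\]
where the pullback is formed along $d^*$.
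\end{lem}

\begin{proof}
The canonical maps $d_!d^*\to(\alpha^\mp)^*\alpha^\pm_!$ are equivalences on
representables by hypothesis, hence everywhere. The restriction functor has a
left adjoint, which sends a pair $(Z^+,Z^-)$ with common restriction $Z$ to the
pushout of
\[
\alpha^+_!Z^+\longleftarrow\alpha^+_!d_!Z\longrightarrow\alpha^-_!Z^-.
\]
After applying $(\alpha^+)^*$, the right arrow becomes invertible and the pushout
becomes $Z^+$. The same holds for the other sign, so the unit is invertible. As
restriction is conservative, it is an equivalence.
\end{proof}

\begin{prop}\label{prop:fork}
There is a framed equivalence $\st{\Gamma N_k}\simeq\st{\widetilde N_k}$.
\end{prop}

\begin{proof}
Both posets are points for $k=0$, so let $k\geq1$. We write the elements of
$\Gamma N_k$ as $(p,q,r,\lambda)$, where $p,q\leq r$. Put
\begin{align*}
H&=\{(a,b,c,\lambda):0\leq a\leq b\leq c\leq k,\ \lambda\in K_a\},\\
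H'&=\{(a,c,\lambda):0\leq a\leq c\leq k,\ \lambda\in K_a\}.
\end{align*}
We omit $\lambda$ from the notation when it is unchanged or empty.

\emph{The equivalence.} The maps
\[
d(a,c)=(a,a,c),\quad g(a,b,c)=(a,c),\quad d'(a,c)=(a,c,c),\quad g'(a,b,c)=(a,b)
\]
form a chain $d\dashv g\dashv d'\dashv g'$. Define
$\alpha^\pm\colon H\to\Gamma N_k$ and $\beta^\pm\colon H\to\widetilde N_k$ by
\begin{align*}
\alpha^+(a,b,c)&=(a,b,c),&\beta^+(a,b,c)&=(a,c,b),\\
\alpha^-(a,b,c)&=(b,a,c),&\beta^-(a,b,c)&=(a,b,c).
\end{align*}
Comparing coordinates shows that $(d,g,\alpha^\pm)$ and $(d',g',\beta^\pm)$
satisfy the hypotheses of Lemma~\ref{lem:double}. Since $d^*\simeq g_!$ and
$d'^*\simeq g'_!$, Corollary~\ref{cor:chain} gives $d'^*S\simeq Sd^*$. The Serre
functors of $\st H$ and $\st{H'}$ thus induce an equivalence of pullbacks
$\Theta\colon\st{\Gamma N_k}\to\st{\widetilde N_k}$ with
$(\beta^\pm)^*\Theta\simeq S(\alpha^\pm)^*$. Passing to left adjoints, we get
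\begin{equation}\label{eq:theta}
\Theta\alpha^\pm_!\simeq\beta^\pm_!S.
\end{equation}
We claim that $\rho=S^{-1}\Theta\simeq\Theta S^{-1}$ is a framed equivalence.

\emph{The levels.} Fix $j\leq k$ and let $H_j=\{c\leq j\}$. The inclusions
$H_j\subseteq H$ and $\widetilde N_j\subseteq\widetilde N_k$ have right adjoints,
which truncate the three numerical coordinates at $j$ and restrict $\lambda$ to
indices at most $j$. These maps have right adjoints $\iota$ in turn. In both
cases, $\iota$ replaces each coordinate equal to $j$ by $k$. It leaves $\lambda$
unchanged unless the first coordinate is $j$, and then it replaces $\lambda$ by
the largest element of $K_k$ that restricts to it. In particular,
$\iota\beta^\pm=\beta^\pm\iota$.

By Corollary~\ref{cor:chain}, $S\st{H_j}$ and $S\st{\widetilde N_j}$ are the
images of the respective functors $\iota_!$. Now $\st{(\Gamma N_k)_j}$ is
generated by the two subcategories $\alpha^\pm_!\st{H_j}$. By \eqref{eq:theta},
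its image under $\Theta$ is generated by the objects
$h_{\beta^\pm\iota(x)}=h_{\iota\beta^\pm(x)}$ with $x\in H_j$. This image is
therefore $S\st{\widetilde N_j}$, and so $\rho$ respects levels.

\emph{The framing.} Let $0\leq n<k$, and consider the square in $H$ with vertices
\[
w_0=(0,0,0),\quad w_1=(0,1,1),\quad w_2=(0,0,n+1),\quad w_3=(0,1,n+1).
\]
Here $w_0$ is the least element and $w_3=w_1\vee w_2$. The same is true of their
images under $\alpha^+$. Let $Z\in\st H$ be the total fiber of the square formed
by the $h_{w_i}$. Exact functors preserve total fibers, so we can compute $SZ$
and $S\alpha^+_!Z$ pointwise from Proposition~\ref{prop:serre}. Each is the
constant sphere, extended by zero, on the ideal of elements lying above neither
of the two middle vertices. In $H$ this ideal is $\{b=0,\ c\leq n\}$, and in
$\Gamma N_k$ it is $\{q=0,\ r\leq n\}$. Both ideals are principal, whence
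\[
SZ\simeq h_{(0,0,n)},\qquad S\alpha^+_!Z\simeq h_{(n,0,n)}.
\]
For $n=k$ the same formulas hold with $Z$ the fiber of $h_{w_0}\to h_{w_1}$. By
\eqref{eq:theta},
\[
\rho\,h_{(n,0,n)}\simeq\Theta\alpha^+_!Z\simeq\beta^+_!SZ\simeq h_{(0,n,0)}.
\]
The elements $(n,0,n)\in\Gamma N_k$ and $(0,n,0)\in\widetilde N_k$ are the images
of $(n,0)\in V_k$ under the two framings. Using $\alpha^-$ and $\beta^-$ gives
the same conclusion for $(0,n)$.
\end{proof}

\begin{thm}\label{thm:UN}
For every $m$ there is a framed equivalence $\st{N_m}\simeq\st{U_m}$. In
particular, $(N_m)_{m\geq0}\sim(U_m)_{m\geq0}$.
\end{thm}

\begin{proof}
Both posets are points for $m=0$. Given the claim for $m$,
Lemmas~\ref{lem:framed} and~\ref{lem:recursion} and
Proposition~\ref{prop:fork} yield framed equivalences
\[
\st{N_{m+1}}\simeq\st{(\widetilde N_m)^\sharp}\simeq\st{(\Gamma N_m)^\sharp}
\simeq\st{(\Gamma U_m)^\sharp}\simeq\st{U_{m+1}}.\qedhere
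\]
\end{proof}

\section{Cambrian lattices and root posets}\label{sec:cambrian}

Finally, we identify the two lattices of a classical root system with the posets
of Construction~\ref{con:P}.

The lattice $\Camb(\Phi,c)$ is the sublattice of the weak order formed by the
$c$-sortable elements \cite{rea:sortable}. We use its description by inversion
sets. Let $\omega$ be the skew-symmetric form with
$\omega(\alpha,\alpha')=-(\alpha,\alpha')$ whenever the simple root $\alpha$
precedes the simple root $\alpha'$ in $c$. For each plane that meets $\Phi$ in an
irreducible system of rank two, list the positive roots of that system in
angular order $(\beta_1,\dots,\beta_r)$, with $\omega(\beta_1,\beta_r)>0$. Then
$\Camb(\Phi,c)$ is the poset of subsets $T\subseteq\Phi^+$ that meet each list
either in an initial segment or in $\{\beta_r\}$. This combines the rank two
characterization of inversion sets with the theorem that the sortable elements
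are the aligned ones \cite[\S4]{rea:clusters}, \cite[\S4]{rs:infinite}.

The following observation is due to Ladkani in the simply laced case
\cite{lad:cluster}.

\begin{lem}\label{lem:coxeter}
The stable equivalence class of $\Camb(\Phi,c)$ does not depend on $c$.
\end{lem}

\begin{proof}
Since the Dynkin diagram is a forest, it suffices to compare $c$ and $scs$ for an
initial letter $s$ of $c$. Let $A$ be the poset of $c$-sortable elements not
above $s$, and let $B$ be the poset of $scs$-sortable elements not above $s$. We
use three facts from \cite{rea:sortable,rs:fans}. The map $b\mapsto sb$ is an
isomorphism from $B$ onto the $c$-sortable elements above $s$. The map
$a\mapsto s\vee a$ is an isomorphism from $A$ onto the $scs$-sortable elements
above $s$. And for $a\in A$, the inversion set of $g(a)=s(s\vee a)$ is that of
$s\vee a$ with the simple root of $s$ removed.

As $s\vee a$ is also $c$-sortable, $g$ is a monotone map $A\to B$. We have
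$a\leq sb$ if and only if $g(a)\leq b$, and $b\leq s\vee a$ if and only if
$b\leq g(a)$. The two Cambrian lattices are thus the cylinder and the opposite
cylinder of $g$, and Example~\ref{eg:cyl} applies.
\end{proof}

Let $e_0,\dots,e_m$ be orthonormal. For indices in $\{1,\dots,m\}$ put
\[
a_{ij}=e_j-e_i\quad(i<j),\qquad b_{ij}=e_i+e_j,\qquad f_i^\pm=e_i\pm e_0.
\]
The positive roots of $\mathrm A_{m-1}$ are the $a_{ij}$. Those of $\mathrm C_m$
are the $a_{ij}$ and the $b_{ij}$. Those of $\mathrm D_{m+1}$ are the $a_{ij}$,
the $b_{ij}$ with $i\neq j$, and the $f_i^\pm$. To the three types we attach the
following cosimplicial poset $X$ and tower $Y$:
\[
\begin{array}{c|ccc}
\Phi&\mathrm A_{m-1}&\mathrm C_m&\mathrm D_{m+1}\\ \hline
X&*&M&U\\
Y_d&*&M(\{1,\dots,d+1\})&N_{d+1}
\end{array}
\]
In each case $X\sim Y$. The first two towers are the underlying towers of $X$,
and the third case follows from Theorem~\ref{thm:UN} by shifting.

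\begin{prop}\label{prop:ideals}
In all three types, $J(\Phi^+)\cong D(1,2,\dots,m;Y)$.
\end{prop}

\begin{proof}
The roots $a_{ij}$ form an ideal of $\Phi^+$, and they are ordered by inclusion
of the intervals $[i,j]$. An ideal of these roots has the form
$\{a_{ij}:j\leq x_i\}$ for a unique sequence $x_1\leq\dots\leq x_m=m$ with
$x_i\geq i$. Setting $d_{m+1-i}=x_i-i$ turns these conditions into $d_1=0$ and
$0\leq d_{j+1}\leq d_j+1$.

Any other positive root with largest index $l$ lies above exactly those $a_{ij}$
with $j\leq l$. So an ideal of $\Phi^+$ consists of such a sequence together with
an ideal of the other roots whose indices are at most $x_1=d_m+1$. Among these
roots, the $b_{ij}$ are ordered as in Construction~\ref{con:MUN}. The $f^+_l$ and
the $f^-_l$ form two mutually incomparable chains. No $b_{ij}$ lies below an
$f_l^\pm$, and $f_l^\pm\leq b_{ij}$ exactly when $l\leq\max(i,j)$. The ideals in
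question therefore form the poset $Y_{d_m}$.
\end{proof}

Let $c$ be the Coxeter element in which the simple roots $b_{11}$ or $f_1^\pm$,
if present, come first, followed by $a_{12},a_{23},\dots$ in this order.

\begin{prop}\label{prop:sortable}
In all three types, $\Camb(\Phi,c)\cong P(I,(-,\dots,-);X)$, where
$I_j=\{m+1-j,\dots,m\}$ for $1\leq j\leq m$.
\end{prop}

\begin{proof}
Evaluation on simple roots shows that $\omega$ is given by $\omega(e_i,e_j)=1$
for $1\leq i<j$ and $\omega(e_0,-)=0$. With $i<j$ throughout, the lists of rank
two are as follows.
\begin{enumerate}
\item $(a_{ij},a_{ik},a_{jk})$ for $j<k$, in all types.
\item $(b_{il},b_{jl},a_{ij})$ for $l\neq i,j$, in types $\mathrm C$ and
$\mathrm D$.
\item $(b_{ii},b_{ij},b_{jj},a_{ij})$, in type $\mathrm C$.
\item $(f_i^\pm,f_j^\pm,a_{ij})$ and $(f_i^\pm,b_{ij},f_j^\mp)$, in type
$\mathrm D$.
\end{enumerate}
A list imposes two kinds of conditions on $T$. If $T$ contains an inner term,
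then it contains all earlier terms. If $T$ contains both outer terms, then it
contains the whole list.

The lists (i) say that $T$ contains $a_{ij}$ exactly for $i<j\leq x_i$, where
$i\leq x_i\leq m$, and that $i<j\leq x_i$ implies $x_j\leq x_i$. These are the
conditions of Construction~\ref{con:P} on the sequence $(x_m,\dots,x_1)$. The
removed sets are the intervals $[i,x_i)$. Let $L'$ be the complement of their
union in $L=\{1,\dots,m\}$.

Next, consider the conditions in (ii)--(iv) that do not mention any $a_{ij}$. In
type $\mathrm C$ they say that the $b_{ij}\in T$ form an ideal $\Lambda\in M(L)$.
In type $\mathrm D$ they say that
\begin{itemize}
\item $f_i^+\in T$ exactly for $i\leq p$ and $f_i^-\in T$ exactly for $i\leq q$,
for some $p,q\in[m]$;
\item the $b_{ij}\in T$ form an ideal among the symbols with distinct indices;
\item $b_{ij}\in T$ implies $\min(i,j)\leq\min(p,q)$;
\item $b_{ij}\in T$ whenever $i\leq p$, $j\leq q$, and $i\neq j$.
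\end{itemize}
Let $\Lambda$ consist of the $b_{ij}\in T$ and the $b_{ii}$ with
$i\leq\min(p,q)$. The four statements then say precisely that
$(p,q,\Lambda)\in U(L)$. In either type we obtain an element $y\in X(L)$.

The remaining conditions say that, for $a_{ij}\in T$, replacing an index $i$ by
$j$ preserves membership in $\Lambda$ and in the two sets $\{f^\pm_l\in T\}$. For
$b_{il}$ with $l\neq i,j$ this is (ii). For $l\in\{i,j\}$ it is (iii) in type
$\mathrm C$, and it follows from (iv) in type $\mathrm D$. Since the sets in
question are ideals, it is equivalent to ask that replacing an index
$l\notin L'$ by $l+1$ preserves membership. This means that their maximal
elements have all indices in $L'$, that is, $y\in X(L')$. Finally, inclusion of
the sets $T$ corresponds to the componentwise order on $(x_m,\dots,x_1,y)$.
\end{proof}

\begin{thm}\label{thm:cambrian}
Let $\Phi$ be a root system of type $\mathrm A_n$, $\mathrm B_n$, $\mathrm C_n$,
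$\mathrm D_n$, or $\mathrm G_2$. For every Coxeter element $c$, the lattices
$\Camb(\Phi,c)$ and $J(\Phi^+)$ are stably equivalent.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:coxeter} it suffices to treat one Coxeter element. For types
$\mathrm A$, $\mathrm C$, and $\mathrm D$, combine
Propositions~\ref{prop:ideals} and~\ref{prop:sortable} with
Theorem~\ref{thm:main}. Types $\mathrm B_n$ and $\mathrm C_n$ have the same Weyl
group and isomorphic root posets.

In type $\mathrm G_2$, the lattices $J(\Phi^+)$ and $\Camb(\Phi,c)$ are the
cylinders of the embeddings $f,f'\colon[1]\to[5]$ with images $\{0,1\}$ and
$\{0,5\}$, respectively. Since $f\dashv\min(-,1)\dashv f'$,
Corollary~\ref{cor:chain} gives $f'_!S\simeq Sf_!$, and Lemma~\ref{lem:unique}
applies.
\end{proof}

\end{document}
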